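\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\avR}{\langle R\rangle}

\title{The critical window for powers of Hamilton cycles in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $k\ge2$, we determine the limiting distribution of the time at which the $k$-th power of a Hamilton cycle appears in the random graph process. The limit is Gaussian for $k=2$, a reflected Gumbel law for $k\ge4$, and a convolution of the two for $k=3$. This gives the location, width and shape of the critical window in $G(n,p)$, where the threshold was known to be $(1+o(1))(e/n)^{1/k}$. For the square of a Hamilton cycle, the window is centred at $\sqrt{e/n}+(2.7265\ldots)/n$ and has width of order $n^{-5/4}$. The main step is a variational argument showing that the logarithm of the number of copies is very close to a Lipschitz function of the graph.
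\end{abstract}

\section{Introduction}
The appearance of a Hamilton cycle in a random graph is understood very precisely: it typically coincides with the moment when the minimum degree reaches two, and the limiting probability is known throughout the critical window~\cite{AKS,Bol,KS}. Much less is known for the $k$-th power $H$ of a Hamilton cycle\footnote{Two vertices are adjacent in $H$ if their distance along the cycle is at most $k$.} with $k\ge2$.

K\"uhn and Osthus~\cite{KO} raised this problem and noted that a theorem of Riordan~\cite{Rio} gives the order $n^{-1/k}$ of the threshold for $k\ge3$. Kahn, Narayanan, and Park~\cite{KNP} obtained the order for $k=2$ and conjectured the constant. Makai, Pasch, Petrova, and Schiller~\cite{MPPS} proved that
\[
p^*=(e/n)^{1/k}
\]
is a sharp threshold for $k\ge4$. Independently, Zhukovskii~\cite{Zhu} proved this for all $k\ge2$, which settled the conjecture. These results locate the threshold up to a factor $1+o(1)$, and we are not aware of any finer ones.

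In this paper, we describe the transition completely for every $k\ge2$. Let $N=\binom n2$, let $(G_m)_{0\le m\le N}$ be the random graph process,\footnote{The edges of $K_n$ are ordered uniformly at random, and $G_m$ consists of the first $m$ of them.} and let $\tau$ be the least $m$ for which $G_m$ contains a copy of $H$. Put
\[
b_2=\frac6e+\frac4{e^2}+\frac2{e^3-e^2}=2.906\ldots,\qquad
b_3=\frac{54}e+\frac{24}{e^2}+\frac{12}{e^3}+\frac4{e^4}+\frac2{e^5-e^4}=23.80\ldots,
\]
and $b_k=0$ for $k\ge4$. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{thm:main}
The following holds for every fixed $x\in\mathbb R$ as $n\to\infty$.
\begin{enumerate}
\item[(i)] Let $k=2$ and $\hat p=\sqrt{e/n}+(2+b_2/4)/n$. Then
\[
\P\Big(\tau\le N\hat p+x\sqrt{b_2N\hat p/8}\Big)\to\Phi(x).
\]
\item[(ii)] Let $k\ge3$. There is a polynomial $g_k(p)=p^2/2+p^3/4+\dotsb$ of degree at most $k$, with rational coefficients depending only on $k$, with the following property. If $\hat p$ is the solution in $[p^*,2p^*]$ of
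\begin{equation}\label{eq:phat}
kn\ln(p/p^*)=ng_k(p)+k^2(1/p-1)+\tfrac12\ln(2n/\pi),
\end{equation}
and $W$ is normal with mean $-b_k/2$ and variance $b_k$, then
\[
\P\Big(\tau>N\hat p\Big(1+\frac{x}{kn}\Big)\Big)\to\E\exp\big(-e^{x+W}\big).
\]
In particular, the limit is $\exp(-e^x)$ for $k\ge4$.
\end{enumerate}
\end{theorem}

The coefficients of $g_k$ are given by a finite computation, described in Section~\ref{app:g}.

\begin{corollary}\label{cor:window}
Fix $k\ge2$ and $x\in\mathbb R$, and let $p=\hat p+x\sqrt{\hat p/N}$. The probability that $G(n,p)$ contains the $k$-th power of a Hamilton cycle tends to $\Phi\big(x/\sqrt{1+b_2/8}\big)$ if $k=2$, and to $\Phi(x)$ if $k\ge3$.
\end{corollary}

The closest result of this precision concerns hypergraphs. Sharpening a theorem of Narayanan and Schacht~\cite{NS}, Chin~\cite{Chin} found the limiting distribution of the number of non-linear Hamilton cycles, and showed that they appear whp\footnote{With high probability, that is, with probability tending to one.} as soon as their expected number diverges. The corresponding statement for $H$ is false. Throughout the window in Corollary~\ref{cor:window}, the expected number of copies is $\exp(\Theta(\sqrt n))$ for $k=2$ and $\exp(\Theta(n^{1-2/k}))$ for $k\ge3$.

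\subsection{Proof strategy}
As in the work of Johansson, Kahn, and Vu~\cite{JKV}, we start from $K_n$, delete random edges, and follow the logarithm of the number $X$ of copies of $H$. This requires that no edge lies in a large proportion of the copies. It also requires a precise estimate of the overlap of two random copies. Both are accessible if the random graph is biased by $X^2$. However, for $k=2$ the second moment exceeds the square of the first by a factor $\exp(\Theta(\sqrt n))$, even if the number of edges is fixed.

Our main idea is a way to remove this bias. By a switching argument, we prove both estimates under the bias $X^2e^{-2f}$ for \emph{every} function $f$ with a small Lipschitz constant. We then let $f$ solve a convex minimization problem, and deduce from its optimality that $Xe^{-f}$ is almost constant. Hence the estimates hold without any bias, and they yield a central limit theorem for $\ln X$ slightly above the threshold.

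It remains to delete the last few edges. For $k=2$, we use a weighted second moment argument, conditionally on the current graph. For $k\ge3$, the copies form large clusters, because a copy admits many local rearrangements. We count the clusters and show that they disappear independently. Their size is responsible for the term $ng_k(p)$ in~\eqref{eq:phat}.

\section{Preliminaries and proof outline}
We fix notation in Section~\ref{sec:notation}, and reduce Theorem~\ref{thm:main} to four statements in Section~\ref{sec:mainproof}.

\subsection{Notions and notation}\label{sec:notation}
Throughout, $k\ge2$ is fixed and $n$ is large. The letters $c,K$ denote positive constants that may change from line to line. All estimates are uniform in $p$ over the stated range. We write $(n)_v$ for the falling factorial, $\E[Y;\mathcal E]$ for $\E[Y\one_{\mathcal E}]$, and $n^{-\omega(1)}$ for a quantity that is $O(n^{-A})$ for every fixed $A$.

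Graphs on $\mathbb Z_n$ are identified with their edge sets. We write $e(F)$ for the number of edges of $F$, $V(F)$ for its set of non-isolated vertices, and $v(F)=|V(F)|$. A function on graphs is \emph{$\theta$-Lipschitz} if adding an edge changes it by at most $\theta$. We set
\[
\varepsilon=\frac1{100k},\quad
\delta=\begin{cases}n^{-0.45}&\text{if }k=2,\\ n^{-3/(2k)}&\text{if }k\ge3,\end{cases}\quad
p_1=(1+\delta)p^*,\quad q=\frac1p-1,\quad\theta=\frac{n^{\varepsilon}}{np}.
\]
Note that $\theta+(p^*)^2=o(\delta)$ for all $p\ge p^*$.

Let $H$ have the edges $\{x,x+i\}$ for $x\in\mathbb Z_n$ and $1\le i\le k$, and let $\mathcal H$ be the set of its \emph{copies} in $K_n$. We will use that
\begin{equation}\label{eq:rigid}
\text{two vertices are consecutive if and only if their closed neighbourhoods share $2k$ vertices.}
\end{equation}
Thus a copy determines its underlying cycle, and $|\mathcal H|=(n-1)!/2$. Let $L=10k^2$. A pair of vertices is \emph{short} in a copy if its distance along the cycle is at most $L$. A \emph{chord} is a short pair that is not an edge. For two copies $H_1,H_2$, let $R=e(H_1\cap H_2)$, and let $R^+\ge R$ be the number of pairs that are short in both. The copies are \emph{close} if $e(H_2\setminus H_1)\le c_0n$, where the constant $c_0<1/2$ is chosen in Lemma~\ref{lem:close}. We write $\P_0,\E_0$ when $H_1=H$ and $H_2$ is uniform in $\mathcal H$.

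Let $X(G)$ be the number of copies in $G$. Let $\xi_a=\xi_a(G)$ be the proportion of them that contain the edge $a$, with $\xi_a=0$ if there are none. Then $\avR=\sum_a\xi_a^2$ is the mean overlap of two independent uniform copies in $G$. Put
\[
\mu_m=\E X(G_m)=|\mathcal H|\frac{(m)_{kn}}{(N)_{kn}},\qquad U(G)=\ln\frac{X(G)}{\mu_{e(G)}},
\]
with $U=-\infty$ if $X=0$. For $p=m/N=\Theta(p^*)$, Stirling's formula gives
\begin{equation}\label{eq:mu}
\mu_m=|\mathcal H|p^{kn}e^{-k^2q+O(1/(np^2))},\qquad
\ln\big(|\mathcal H|p^{kn}\big)=kn\ln(p/p^*)-\tfrac12\ln(2n/\pi)+o(1).
\end{equation}

A \emph{piece} is a pair $\gamma=(C,\phi)$, where $C\subset H$ is non-empty and connected, and $\phi\colon V(C)\to\mathbb Z_n$ is an embedding of $C$ into $H$. We write $e(\gamma)=e(C)$ and $v(\gamma)=v(C)$, and call $d(\gamma)=d(C)=kv(C)-e(C)$ the \emph{deficiency}. Define
\[
z(\gamma)=\frac{p^{-e(\gamma)}}{n^{v(\gamma)}},\qquad
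y(\gamma)=\frac{q^{e(\gamma)}}{n^{v(\gamma)}},\qquad
\bar R=\sum_\gamma\frac{e(\gamma)y(\gamma)}{1-p},\qquad
s^2(p)=\sum_{\gamma:\,v(\gamma)\ge3}y(\gamma).
\]
There are $2k^2n^2$ pieces with two vertices, so $\sum_\gamma y(\gamma)=2k^2q+s^2(p)$.

\subsection{Proof of the main result}\label{sec:mainproof}
The core of the paper is the following limit theorem for the number of copies.

\begin{theorem}\label{thm:count}
Let $p_1\le p<1$, $G\sim G(n,p)$, and let $\lambda=O(1)$ be real. Then $\P(X(G)=0)=n^{-\omega(1)}$ and
\[
\E\big[e^{i\lambda U(G)};X(G)>0\big]=\exp\Big(-\frac{i\lambda+\lambda^2}2s^2(p)\Big)+O\Big(\frac{|\lambda|n^{\varepsilon}}{np^2}\Big)+n^{-\omega(1)}.
\]
\end{theorem}

\begin{lemma}\label{lem:variance}
We have $s^2(p_1)=b_2/p^*+O(n^{0.05})$ for $k=2$, and $s^2(p_1)=b_k+o(1)$ for $k\ge3$.
\end{lemma}

Let $M\sim\mathrm{Bin}(N,p_1)$ be independent of the process, so that $G_M\sim G(n,p_1)$. The next two propositions take us from $G_M$ down to the hitting time.

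\begin{proposition}\label{prop:square}
Let $k=2$ and $cn\le m-Np^*\le Kn$. The probability that $\mu_me^{U(G_M)}\ge\exp(n^{0.2})$ and $X(G_m)=0$ is $o(1)$.
\end{proposition}

\begin{proposition}\label{prop:higher}
Let $k\ge3$, let $g_k$ be as in Lemma~\ref{lem:weight}, and let $m(x)=\lfloor N\hat p(1+x/(kn))\rfloor$. For fixed $x$, we have $\P(\tau>m(x))=\E\exp(-e^{x+U(G_M)})+o(1)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $U=U(G_M)$ and $s=s(p_1)$. For $k\ge3$, Theorem~\ref{thm:count} and Lemma~\ref{lem:variance} show that $U$ converges in distribution to $W$. So (ii) follows from Proposition~\ref{prop:higher}.

Let $k=2$, so that $s=\Theta(n^{1/4})$. Theorem~\ref{thm:count}, with $\lambda$ a constant multiple of $1/s$, shows that $(U+s^2/2)/s$ is asymptotically standard normal. For $m=\lfloor N\hat p+x\sqrt{b_2N\hat p/8}\rfloor$, equation~\eqref{eq:mu} gives
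\[
\ln\mu_m=\frac{b_2}{2p^*}+x\sqrt{b_2/p^*}+O(\ln n)=s^2/2+xs+o(s).
\]
Hence $\mu_me^U\ge\exp(n^{0.2})$ with probability $\Phi(x)+o(1)$, and $\mu_me^U\le1/n$ with probability $1-\Phi(x)+o(1)$. In the first case we apply Proposition~\ref{prop:square}. In the second we apply Markov's inequality, since whp $M>m$, and then $\E[X(G_m)\mid G_M]=\mu_me^U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:window}]
The probability equals $\P(\tau\le M')$, where $M'\sim\mathrm{Bin}(N,p)$ is independent of $\tau$. After subtracting $N\hat p$ and dividing by $\sqrt{N\hat p}$, the variable $M'$ converges to a normal variable with mean $x$ and variance $1$. On the same scale, $\tau$ converges to a centred normal variable with variance $b_2/8$ if $k=2$, and to $0$ if $k\ge3$.
\end{proof}

\subsection{Overview of the rest of the paper}
Section~\ref{sec:overlap} contains the counting estimates, and Section~\ref{sec:biased} the switching arguments. In Section~\ref{sec:lip} we remove the bias and prove Theorem~\ref{thm:count}. Propositions~\ref{prop:square} and~\ref{prop:higher} are proved in Sections~\ref{sec:square} and~\ref{sec:higher}. The constants $b_k$ and the polynomials $g_k$ are computed in the appendix.

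\section{Overlapping copies}\label{sec:overlap}
\subsection{Close copies}\label{sec:close}
Let $H'\ne H$ be close to $H$. Edges of $H'\setminus H$ are \emph{new}, and edges of $H\setminus H'$ are \emph{lost}. Every vertex meets equally many new and lost edges, and it is \emph{intact} if it meets none. By~\eqref{eq:rigid}, the maximal runs of consecutive intact vertices are the same paths in both cycles. Those with at least $3k$ vertices are \emph{segments}; there is at least one if $c_0$ is small.

Removing the $r$ segments from the cycle of $H$ leaves $r$ arcs, the \emph{zones} of $H$. The $k$ vertices on either side of a zone form its two \emph{flanks}. The zones of $H'$ are defined in the same way. Every lost edge lies in a zone of $H$, and every new edge lies in a zone of $H'$.

\begin{lemma}\label{lem:zone}
If a zone $I$ of $H$ contains at most $k$ lost edges, then $I$ is contained in a zone $I'$ of $H'$ with the same flanks. If $I'\neq I$, then $I$ contains exactly $k$ lost edges and $I'$ contains more than $k$ new edges.
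\end{lemma}
\begin{proof}
Let $\bar I$ be $I$ together with its flanks. For each $i\le k$, there are $i$ paths with constant step $i$ from one flank to the other. These $\binom{k+1}2>k$ paths are edge-disjoint, and every vertex of $I$ is an inner vertex of $k$ of them. The flanks are cliques in both copies. So $\bar I$ is connected in $H\cap H'$. Different zones of $H'$, taken with their flanks, are not adjacent in $H'$, which proves the first claim.

Suppose that $x\in I'\setminus I$, and list $\bar I$ in the order of $H'$. Edges of $H'$ only join vertices at most $k$ apart in the list. The $k$ pairs that are exactly $k$ apart and lie on opposite sides of $x$ are non-edges. So $H'$ has at least $k$ fewer edges on $\bar I$ than $H$ has. Finally, if $I'$ had at most $k$ new edges, then the first claim with the roles exchanged would give $I'\subset I$.
\end{proof}

A zone is \emph{small} if it has at most $k$ lost edges and $I'=I$. It then has at most $6k^2$ vertices. A \emph{move} of $H$ is a copy with exactly one zone, this zone being small. A move has between $2$ and $k$ new edges, all of them chords. There are $O(n)$ moves, and each chord is new in $O(1)$ of them. A set of moves is \emph{compatible} if any two of their zones are separated by at least $3k$ vertices. Such moves can be performed simultaneously, and different compatible sets give different copies.

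A close copy is \emph{reduced} if it has no small zone; this includes $H$ itself. Restoring the order of $H$ on a small zone removes that zone and affects no other. Therefore:
\begin{equation}\label{eq:decomp}
\parbox{0.85\textwidth}{every close copy is determined by a reduced copy and a compatible set of moves, and its set of new edges is the disjoint union of theirs.}
\end{equation}

\begin{lemma}\label{lem:close}
If $c_0$ is small enough and $p^*\le p\le2p^*$, then
\[
\sum_{H'\ne H\text{ reduced}}p^{e(H'\setminus H)}=o(1)\qquad\text{and}\qquad\sum_{H'\text{ close to }H}p^{e(H'\setminus H)}\le e^{O(np^2)}.
\]
\end{lemma}
\begin{proof}
Consider a reduced copy with $j\ge1$ new edges and $r$ segments. Apply Lemma~\ref{lem:zone} in both directions. Each of the $2r$ zones of $H$ and $H'$ has at least $k$ lost or new edges, respectively, and those with exactly $k$ are matched injectively to zones with more. Hence $r\le j/(k+1/2)$.

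There are at most $2j$ non-intact vertices, and successive ones in a zone are at distance at most $3k$. So they can be chosen in at most $\binom nrK^j\le(n/j)^r(eK)^j$ ways. The cycle of $H'$ is an arrangement of at most $4j$ objects, namely these vertices and the maximal intact runs. Start with a fixed segment and add the objects one by one. The next object and its direction are determined by its first vertex. If this vertex is an $H$-neighbour of one of the previous $k$ vertices, there are at most $2k^2$ choices. Otherwise there are at most $2j$ choices, and the step creates $k$ new edges, so this happens at most $j/k$ times.

The reduced copies with $j$ new edges thus contribute at most
\[
K^jp^j(n/j)^{j/(k+1/2)}j^{j/k}\le\Big(K'(j/n)^{1/(k(2k+1))}\Big)^j.
\]
The sum over $1\le j\le c_0n$ is $o(1)$ for small $c_0$. By~\eqref{eq:decomp}, the second sum in the lemma is at most $(1+o(1))(1+p^2)^{O(n)}$.
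\end{proof}

Combining this with~\eqref{eq:mu} and monotonicity in $p$, we obtain
\begin{equation}\label{eq:closemass}
\E_0[p^{-R};\text{close}]\le e^{-cn\delta}\qquad\text{for }(1+\delta/2)p^*\le p\le1.
\end{equation}

\subsection{Copies that are not close}
Following Riordan~\cite{Rio}, we expand over subgraphs of $H$. As in~\cite{MPPS,Zhu}, we use that vertices of full degree leave little freedom for an embedding.

\begin{lemma}\label{lem:pieces}
There are at most $nK^{d+1}\sum_{i\le2d}\binom vi$ connected subgraphs of $H$ with $v$ vertices and deficiency $d$, and each has at most $nK^{d+1}$ embeddings into $H$. Moreover, for fixed $0<\rho<1$ and $D$, and $p^*\le t\le2p^*$,
\begin{equation}\label{eq:gen}
\sum_{\gamma:\,d(\gamma)\ge D}t^{d(\gamma)}\rho^{v(\gamma)}=O(n^2t^D),\qquad\sum_\gamma t^{d(\gamma)}\rho^{v(\gamma)}=O(1/p^*).
\end{equation}
\end{lemma}
\begin{proof}
Call a vertex of $C$ \emph{full} if it has degree $2k$ in $C$. At most $2d$ vertices are not full. As $C$ is connected, $V(C)$ can be listed in cyclic order with steps of length at most $k$, and a full vertex is followed by a step of length one. So $C$ is determined by its first vertex, the ranks of the non-full vertices, and the neighbourhood and next step of each non-full vertex.

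By~\eqref{eq:rigid}, an embedding maps a run of full vertices to a run, in one of two directions. The maximal runs and the non-full vertices split $V(C)$ into at most $4d+1$ parts. Embedding them in a connected order gives at most $n(4k)^{4d+1}$ possibilities.

Choose $\eta\in(0,1)$ with $(1+\eta)\rho<1$. The bound $\sum_{i\le2d}\binom vi\le\eta^{-2d}(1+\eta)^v$ gives the first estimate in~\eqref{eq:gen}. It also shows that pieces with $v>n/(2k)$ contribute $O(e^{-cn})$. In any other piece, the $i$-th vertex has at most $\min\{i-1,k\}$ earlier neighbours, so
\begin{equation}\label{eq:mindef}
d\ge\sum_{i=0}^{v-1}(k-i)_+\ge2k-1.
\end{equation}
Since $n^2t^{2k-1}=O(1/p^*)$, the second estimate follows.
\end{proof}

For $p\ge p^*$ we have $z(\gamma)\le(p^*/p)(p^*)^{d(\gamma)}e^{-v(\gamma)}$. As $5/2<e$, this gives
\begin{equation}\label{eq:zsum}
\sum_\gamma z(\gamma)(5/2)^{v(\gamma)}=O(1/p),\qquad\sum_{\gamma:\,d(\gamma)\ge D}z(\gamma)(5/2)^{v(\gamma)}=O(n^{2-D/k}).
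\end{equation}
In particular, $\bar R=\sum_\gamma e(\gamma)z(\gamma)+O(1)=O(1/p)$.

\begin{lemma}\label{lem:far}
For $p^*\le p\le1$ and $t\ge0$, we have $\E_0[p^{-R};R^+\ge t,\text{ not close}]\le e^{K/p-ct}$.
\end{lemma}
\begin{proof}
We may assume that $t\le Ln$. For $S\subset H$, the probability $\P_0(S\subset H_2)$ is the number of embeddings of $S$ into $H$ divided by $(n)_{v(S)}$. A subgraph with an embedding is determined by a set of pieces, one for each component.

First consider the case where $S=H\cap H_2$ has $n-u>n/2$ vertices. As the copies are not close, $ku+d(S)>c_0n$, where $d(S)=kv(S)-e(S)$. Using $n!\ge(n/e)^n$ and $u!\le n(u/e)^u$, we get
\[
\frac{p^{-e(S)}}{(n)_{n-u}}\le(p^*)^{d(S)}\Big(\frac ne\Big)^{n-u}\frac{u!}{n!}\le n(p^*)^{d(S)}2^{-u}\le n2^{-c_0n/(2k)}(2p^*)^{d(S)}\rho^{v(S)},
\]
where $\rho=2^{-c_0/(2k)}$. By~\eqref{eq:gen}, the sum over all sets of pieces is at most $e^{-cn}$.

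In the remaining case we expand $p^{-R}=\sum_{S\subset H\cap H_2}q^{e(S)}$, and only graphs with $v(S)\le n/2$ appear. For these $(n)_{v(S)}\ge(n/2)^{v(S)}$, so~\eqref{eq:zsum} gives
\begin{equation}\label{eq:Ssum}
\sum_{S:\,v(S)\le n/2}(5/4)^{v(S)}q^{e(S)}\P_0(S\subset H_2)\le e^{O(1/p)}.
\end{equation}
This deals with the terms with $v(S)\ge t/(4L)$. If $v(S)<t/(4L)\le n/4$ and $R^+\ge t$, then at least $t/2$ common short pairs avoid $V(S)$, and they contain a matching of size $i=\lceil t/(8L)\rceil$. Given the positions of $V(S)$ in $H_2$, this has probability at most $\binom{Ln}i(K/n)^i=O(e^{-i})$. Now apply~\eqref{eq:Ssum} again.
\end{proof}

\section{Biased random graphs}\label{sec:biased}
In this section, $p_1\le p<1$ and $f$ is an arbitrary $O(\theta)$-Lipschitz function. Constants may depend on the constant in this assumption, but not otherwise on $f$. Let $\nu=\nu_{p,f}$ be the distribution on triples $(G,H_1,H_2)$, where $H_1,H_2$ are copies in $G$, with weights proportional to $\P(G(n,p)=G)e^{-2f(G)}$. Thus $G$ is biased by $X^2e^{-2f}$, and given $G$, the two copies are independent and uniform.

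We can also write $G=G^\circ\cup H_1\cup H_2$, where $(G^\circ,H_1,H_2)$ has weight proportional to $\P(G(n,p)=G^\circ)p^{-R}e^{-2f(G)}$. Whenever we condition on $G^\circ$ and $H_1$, we relabel the vertices so that $H_1=H$. We then represent $H_2$ as $\sigma^{-1}(H)$, with $\sigma$ uniform among the $2n$ suitable permutations. The weight of $\sigma$ is proportional to $p^{-R}e^{\Psi(\sigma)}$, where changing $\sigma$ at $v$ points changes $\Psi$ by $O(v\theta)$.

Let $\mathcal S$ be the event $R\le K_1n\theta$, for a large constant $K_1$. Since $\Psi$ varies by $O(n\theta)$ and $\E_0p^{-R}\ge1$, Lemma~\ref{lem:far} and~\eqref{eq:closemass} give
\begin{equation}\label{eq:apriori}
\nu(\mathcal S^c)\le e^{O(n\theta)}\E_0[p^{-R};\mathcal S^c]\le e^{-n\theta}=n^{-\omega(1)}.
\end{equation}

\subsection{Switching}
Condition on $G^\circ$ and $H_1=H$, and let $S\subset H\cap H_2$. Let $\gamma=(C,\phi)$ be a piece, or more generally any subgraph of $H$ with an embedding. We say that $\gamma$ \emph{occurs in $S$} if $C$ is a union of components of $S$ and $\sigma$ extends $\phi$. In that case, for an injection $\iota\colon V(C)\to\mathbb Z_n\setminus V(S)$, define the \emph{switch}
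\[
\sigma'=\sigma\circ\prod_{x\in V(C)}(x\ \ \iota(x)),\qquad S'=S\setminus C.
\]
The edges of $S'$ remain common to both copies. For fixed $\gamma$, we can recover $\iota=\sigma'^{-1}\circ\phi$, and then $\sigma$, from $\sigma'$. In fact, $(\sigma,S,\iota)\mapsto(\sigma',S')$ is a bijection onto the pairs with $S'\subset H\cap\sigma'^{-1}(H)$ for which $V(S')$, $V(C)$ and $\sigma'^{-1}\phi(V(C))$ are pairwise disjoint.

When $S=H\cap H_2$, the switch decreases $R$ by at most $e(\gamma)$. So the conditional probabilities satisfy
\begin{equation}\label{eq:switch}
\nu(\sigma)\le p^{-e(\gamma)}e^{O(v(\gamma)\theta)}\nu(\sigma').
\end{equation}
On $\mathcal S$ there are $n^{v(\gamma)}e^{-O(v(\gamma)\theta)}$ choices for $\iota$. Applying this to a union of distinct pieces $\gamma_1,\dots,\gamma_r$, we get
\begin{equation}\label{eq:joint}
\nu(\mathcal S\text{ holds and }\gamma_1,\dots,\gamma_r\text{ occur in }H\cap H_2)\le\prod_{i=1}^rz(\gamma_i)e^{O(v(\gamma_i)\theta)}.
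\end{equation}

We will also average over the \emph{rotations} $(C+i,\phi(\cdot-i)+j)$ of a piece, with $i,j\in\mathbb Z_n$. They shift $V(C)$ and $\phi(V(C))$ uniformly and independently.

\begin{lemma}\label{lem:mean}
We have $\E_\nu R=\bar R+O(\theta/p)$. For $0\le\lambda=o(1)$,
\[
\E_\nu[e^{\lambda R};\mathcal S]\le\exp\big(\lambda\bar R+O(\lambda+\lambda\theta/p+\lambda^2/p)\big).
\]
\end{lemma}
\begin{proof}
Let $S$ contain each edge of $H\cap H_2$ independently with probability $1-p$. Then $(\sigma,S)$ has weight proportional to $q^{e(S)}e^{\Psi(\sigma)}$. Fix a piece $\gamma=(C,\phi)$ with $v$ vertices. Let $\mathcal O_\gamma$ be the event that it occurs in $S$, and $\mathcal D_\gamma$ the event that $V(S)$, $V(C)$ and $\sigma^{-1}\phi(V(C))$ are pairwise disjoint. The bijection above gives
\[
\E_\nu\big[(n-v(S))_v;\mathcal O_\gamma\big]=q^{e(\gamma)}e^{O(v\theta)}\nu(\mathcal D_\gamma).
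\]
Hence $\nu(\mathcal O_\gamma\cap\mathcal S)\le y(\gamma)e^{O(v\theta)}$ and $\nu(\mathcal O_\gamma)\ge y(\gamma)e^{-O(v\theta)}\nu(\mathcal D_\gamma)$. By~\eqref{eq:apriori}, the average of $1-\nu(\mathcal D_\gamma)$ over rotations is at most $(2v\E_\nu v(S)+v^2)/n=O(v^2\theta)$. Now $(1-p)\E_\nu R=\sum_\gamma e(\gamma)\nu(\mathcal O_\gamma)$, and the same identity holds with both sides restricted to $\mathcal S$. The first claim follows from~\eqref{eq:zsum}, \eqref{eq:apriori} and $y(\gamma)\le(1-p)z(\gamma)$.

For the second claim, write $e^{\lambda R}$ as the product of $1+(e^{\lambda e(\gamma)}-1)$ over the pieces occurring in $H\cap H_2$, and expand. By~\eqref{eq:joint}, the expectation on $\mathcal S$ is at most
\[
\exp\Big(\sum_\gamma z(\gamma)e^{O(v(\gamma)\theta)}\big(e^{\lambda e(\gamma)}-1\big)\Big),
\]
and~\eqref{eq:zsum} completes the proof.
\end{proof}

\subsection{Heavy edges}
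An edge $a$ is \emph{$t$-heavy} in $G$ if $\xi_a(G)\ge t$. We show that switching away a heavy common edge usually leaves a slightly less heavy edge at the site of the switch. This gives a recursion.

\begin{lemma}\label{lem:heavy}
Under $\nu$, the expected number of $(\theta/2)$-heavy edges is $n^{-\omega(1)}$.
\end{lemma}
\begin{proof}
Fix $A>0$. Call a connected subgraph $C$ of a copy \emph{simple} if $v(C)\le\ln^2n$ and $d(C)\le D$. By~\eqref{eq:zsum}, \eqref{eq:apriori} and~\eqref{eq:joint}, we can choose the constant $D$ so that, with probability $1-O(n^{-A-1})$, the event $\mathcal S$ holds and all components of $H_1\cap H_2$ are simple. By Lemma~\ref{lem:pieces} and rotational symmetry, an edge of a copy lies in at most $\kappa=(\ln n)^{O(1)}$ simple subgraphs of that copy. We take $\kappa\ge k\ln^2n$.

Let $h(t)=\E_\nu\sum_a\xi_a\one_{\xi_a\ge t}$. This is the expected number of $t$-heavy edges in $H_1$, and also in $H_2$. We claim that, for $0<t\le1$,
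\begin{equation}\label{eq:rec}
t\,h(t)\le O\Big(\frac1{np}\Big)\,h\Big(\frac t{8\kappa}\Big)+O(n^{-A}).
\end{equation}

Let $Q=\E_\nu\sum_a\xi_a^2\one_{\xi_a\ge t}\ge t\,h(t)$ be the expected number of $t$-heavy edges in $H_1\cap H_2$. Take uniform vertices $u_1,u_2,\dots$, independent of each other and of everything else. For a simple $C\subset H_2$, let $B(C)$ be the set of edges of $H_2\setminus C$ that meet $V(C)\cup\{u_1,\dots,u_{v(C)}\}$. For $a\in C$, call $(a,C)$ \emph{fragile} if fewer than $tX(G)/(4\kappa)$ copies in $G$ contain $a$ and avoid $B(C)$. This depends only on $G$, $H_2$ and the $u_i$.

Call a component $C$ of $H_1\cap H_2$ \emph{valid} if it is simple and $u_1,\dots,u_{v(C)}$ are distinct vertices outside $V(H_1\cap H_2)$. In that case $H_1$ avoids $B(C)$. On $\mathcal S$, a simple component is valid with probability $1-o(1)$ over the $u_i$. So the expected number of $t$-heavy edges in valid components is at least $3Q/4-O(n^{-A})$.

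Now fix $G$, $H_2$, the $u_i$ and a $t$-heavy edge $a\in H_2$. Since $H_1$ is a uniform copy in $G$, the probability that $a$ lies in a valid component $C$ with $(a,C)$ fragile is at most $\kappa\cdot t/(4\kappa)\le\xi_a/4$. The expected number of such edges is thus at most $Q/4$. Call the other $t$-heavy edges in valid components \emph{useful}. Their expected number is at least $Q/2-O(n^{-A})$.

Let $a$ be useful, and let $\gamma=(C,\phi)$ be the piece containing it that occurs in $H_1\cap H_2$. Switch $\gamma$, with $\iota$ sending the $i$-th vertex of $C$ to $u_i$. This gives a copy $H_2'$ and a graph $G'=G^\circ\cup H_1\cup H_2'$ with $G\setminus G'\subset B(C)$. If $X(G')\le2X(G)$, then $a$ is $t/(8\kappa)$-heavy in $G'$, because $(a,C)$ is not fragile. Otherwise, at least half of the copies in $G'$ use an edge of $G'\setminus G\subset H_2'$. There are at most $4k\ln^2n$ such edges, so one of them is $1/(8\kappa)$-heavy. In both cases, the following event $\mathcal E_\gamma$ holds after the switch:
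\[
\text{some $t/(8\kappa)$-heavy edge of $H_1\cup H_2$ meets }V(C)\cup\sigma^{-1}\phi(V(C)).
\]

Each injection $\iota$ has probability $n^{-v(\gamma)}$, and $(\sigma,\iota)\mapsto\sigma'$ is injective for fixed $\gamma$. So by~\eqref{eq:switch}, the expected number of useful edges is at most
\[
\sum_\gamma e(\gamma)z(\gamma)e^{O(v(\gamma)\theta)}\nu(\mathcal E_\gamma).
\]
The average of $\nu(\mathcal E_\gamma)$ over rotations is at most $8v(\gamma)h(t/(8\kappa))/n$. With~\eqref{eq:zsum}, this proves~\eqref{eq:rec}.

Put $t_i=(8\kappa)^{-i}\theta/2$. For bounded $i$, inequality~\eqref{eq:rec} gives $h(t_i)\le n^{-\varepsilon/2}h(t_{i+1})+O(n^{1-A})$. Since $h\le kn$, after $\lceil2A/\varepsilon\rceil$ steps we get $h(\theta/2)=O(n^{1-A})$. The expectation in the lemma is at most $2h(\theta/2)/\theta=O(n^{2-A})$, and $A$ was arbitrary.
\end{proof}

\section{Removing the bias}\label{sec:lip}
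\subsection{Lipschitz approximation}
The next two results hold for any $0<p<1$ and $0<\theta\le1$, and do not involve $H$. Expectations refer to $G\sim G(n,p)$. Write
\[
\nabla_ag(G)=g(G\cup\{a\})-g(G\setminus\{a\}),\qquad V_a(g)=\E(|\nabla_ag|-\theta)_+.
\]
The idea of repairing a function one coordinate at a time comes from property testing; see Jha and Raskhodnikova~\cite{JR}, and~\cite{DJRT} for product measures. The contraction argument below is that of Crandall and Tartar~\cite{CT}.

\begin{lemma}\label{lem:repair}
For every real function $g$, there is a $\theta$-Lipschitz $g'$ with $\E|g-g'|\le2p\sum_aV_a(g)$.
\end{lemma}
\begin{proof}
For $u\colon\{0,1\}\to\mathbb R$, let $Tu$ have the same mean $pu(1)+(1-p)u(0)$ as $u$, with the difference $u(1)-u(0)$ truncated to $[-\theta,\theta]$. Both values of $Tu$ are non-decreasing in $u(0)$ and $u(1)$, and $T$ commutes with adding constants. Hence, for any $u,u'$,
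\[
\E(Tu-Tu'-\theta)_+\le\E\big[T\max\{u,u'+\theta\}-T(u'+\theta)\big]=\E(u-u'-\theta)_+.
\]
Let $T_a$ apply $T$ in coordinate $a$. The inequality shows that $V_{a'}(T_ag)\le V_{a'}(g)$ for $a'\ne a$. Also, $V_a(T_ag)=0$ and $\E|T_ag-g|=2p(1-p)V_a(g)$. Apply all the operators $T_a$ in turn.
\end{proof}

\begin{proposition}\label{prop:lip}
Let $X\ge0$ be any increasing function on graphs that is not identically zero. Let $B(G)$ be the number of $a\in G$ with $X(G\setminus\{a\})<e^{-\theta}X(G)$. Suppose that $\beta\le1$ and
\[
\E[X^2e^{-2f}B]\le\beta\,\E[X^2e^{-2f}]\qquad\text{for every $\theta$-Lipschitz $f$.}
\]
Then there is a $\theta$-Lipschitz $f$ such that $Y=Xe^{-f}$ satisfies $\E Y^2=1$ and $\E|Y^2-1|=O(\sqrt\beta)$.
\end{proposition}
\begin{proof}
Let $f$ minimize $\frac12\E[X^2e^{-2f}]+\E f$ over the convex set of $\theta$-Lipschitz functions. A minimizer exists, since this set is compact modulo constants and the functional tends to infinity as $|\E f|\to\infty$. Differentiating along line segments gives
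\begin{equation}\label{eq:opt}
\E[(Y^2-1)(g-f)]\le0\qquad\text{for every $\theta$-Lipschitz $g$.}
\end{equation}
Taking $g=f\pm1$ shows that $\E Y^2=1$.

For an integer $\ell\ge0$, put $h_\ell=\min\{1,(\ln Y-\ell)_+\}$. Then $f+h_\ell$ is the median of $f$, $\ln X-\ell$ and $f+1$. Let $a\in G$. If $Y(G)\le e^{\ell-1}$, then $h_\ell$ vanishes at both $G$ and $G\setminus\{a\}$. If $Y(G)>e^{\ell-1}$ and $a$ is not counted by $B(G)$, then deleting $a$ changes each of the three functions by at most $\theta$. In both cases $|\nabla_a(f+h_\ell)|\le\theta$, and in all cases $|\nabla_a(f+h_\ell)|\le\theta+1$. By Lemma~\ref{lem:repair}, there is a $\theta$-Lipschitz $g$ with
\[
\E|g-f-h_\ell|\le2\E[B;Y>e^{\ell-1}].
\]
Replacing $g$ by $\max\{g,f\}$, we may assume that $g\ge f$. Then~\eqref{eq:opt} remains true with $Y_\ell=\min\{Y,e^{\ell+1}\}$ in place of $Y$, and so
\[
\E[(Y_\ell^2-1)h_\ell]\le2e^{2\ell+2}\E[B;Y>e^{\ell-1}].
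\]
Sum over $\ell$. The right-hand sides add up to $O(\E[Y^2B])=O(\beta)$. On the left, each $(Y_\ell^2-1)h_\ell$ is non-negative, and their sum is at least $c(Y-1)_+^2$. To see this, use $\ell=0$ if $Y\le e$, and $\ell=\lfloor\ln Y\rfloor-1$ otherwise. Thus $\E(Y-1)_+^2=O(\beta)$. Since $\E Y^2=1$, we conclude that
\[
\E|Y^2-1|=2\E(Y^2-1)_+=2\E(Y-1)_+^2+4\E(Y-1)_+=O(\sqrt\beta).\qedhere
\]
\end{proof}

We return to our usual $X$ and $\theta$. An edge counted by $B$ is $(\theta/2)$-heavy, so Lemma~\ref{lem:heavy} verifies the hypothesis with $\beta=n^{-\omega(1)}$. Under $\nu_{p,f}$, the law of $G$ has density $Y^2$ with respect to $G(n,p)$. This gives the following.

\begin{corollary}\label{cor:unbias}
For $p_1\le p<1$, there is a $\theta$-Lipschitz $f_p$ such that $\E[X^2e^{-2f_p}]=1$ and the law of $G$ under $\nu_{p,f_p}$ is within total variation distance $n^{-\omega(1)}$ of $G(n,p)$. With probability $1-n^{-\omega(1)}$, the graph $G(n,p)$ satisfies $X>0$ and $|\ln X-f_p|=n^{-\omega(1)}$, and has no $(\theta/2)$-heavy edge.
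\end{corollary}

\subsection{Proof of Theorem~\ref{thm:count}}
The first assertion is part of Corollary~\ref{cor:unbias}. Let $\chi=e^{i\lambda U}$ if $X>0$, and $\chi=0$ otherwise. Write $p=e^{-t}$ and $\varphi(t)=\E\chi(G(n,p))$. Then $\varphi(0)=1$ and
\[
\varphi'(t)=\E\sum_{a\in G}\big(\chi(G\setminus\{a\})-\chi(G)\big).
\]
At a cost of $n^{-\omega(1)}$, we may assume that $G$ has the properties in Corollary~\ref{cor:unbias}, and that $m=e(G)=(1+O(\theta))Np$. Since $\mu_{m-1}/\mu_m=1-kn/m$, we have
\[
\chi(G\setminus\{a\})=\chi(G)(1-\zeta_a)^{i\lambda},\qquad\text{where}\quad\zeta_a=\frac{\xi_a-kn/m}{1-kn/m}=O(\theta).
\]
Moreover, $\sum_{a\in G}\zeta_a=0$ and $\sum_{a\in G}\zeta_a^2=(1+O(\theta))(\avR-(kn)^2/m)$. Lemma~\ref{lem:mean} and Corollary~\ref{cor:unbias} give $\E\avR=O(1/p)$. A Taylor expansion therefore yields
\begin{equation}\label{eq:ode}
\varphi'(t)=-\frac{i\lambda+\lambda^2}2\,\E\big[\chi\cdot(\avR-2k^2/p)\big]+O(|\lambda|\theta/p)+n^{-\omega(1)}.
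\end{equation}

Next we replace $\avR$ by $\bar R$. The function $u(G)=f_p(G)-\ln\mu_{\max\{e(G),\lceil Np/2\rceil\}}$ is $2\theta$-Lipschitz, and $\E|\chi-e^{i\lambda u}|=n^{-\omega(1)}$. Let $\psi$ be one of the functions $1$, $2+\cos\lambda u$ and $2+\sin\lambda u$. Then $f_p-\frac12\ln\psi$ is $O(\theta)$-Lipschitz. Applying Lemma~\ref{lem:mean} to it, and then Corollary~\ref{cor:unbias}, gives $\E[\psi\cdot(\avR-\bar R)]=O(\theta/p)$. By linearity, $\E[\chi\cdot(\avR-\bar R)]=O(\theta/p)$.

Since $dq/dt=1/p$, we have $\bar R-2k^2/p=ds^2/dt\ge0$. So~\eqref{eq:ode} becomes
\[
\varphi'(t)=-\frac{i\lambda+\lambda^2}2\,\frac{ds^2}{dt}\,\varphi(t)+O\big(|\lambda|n^{\varepsilon-1}e^{2t}\big)+n^{-\omega(1)}.
\]
The coefficient of $\varphi(t)$ has non-positive real part, so errors are not amplified. Integrating from $t=0$, where $s^2=0$, proves the theorem.\qed

\section{Squares of Hamilton cycles}\label{sec:square}
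In this section we prove Proposition~\ref{prop:square}. Let $k=2$, $p=p_1$, $G=G_M$ and $X=X(G)$. For a graph $F$, write $\xi(F)=\sum_{a\in F}\xi_a$.

\begin{lemma}\label{lem:typical}
Whp, $G$ has the following properties.
\begin{enumerate}
\item[(a)] We have $\avR\le\bar R+n^{0.4}$, and at least half of the copies $H_1\subset G$ satisfy $\xi(H_1)\ge\bar R-n^{0.4}$.
\item[(b)] The sum of $(1+\delta)^R$ over the pairs of copies in $G$ that are not close and have $R>\bar R+n^{0.35}$ is at most $X^2\exp(-n^{0.1})$.
\item[(c)] There are at most $nX$ ordered pairs of close copies in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f=f_p$. By Corollary~\ref{cor:unbias}, we may prove (a) and (b) under $\nu=\nu_{p,f}$. Lemma~\ref{lem:mean} with $\lambda=n^{-0.2}$ gives
\begin{equation}\label{eq:tail}
\nu(R>\bar R+n^{0.35},\,\mathcal S)\le\exp(-n^{0.15}/2).
\end{equation}
Together with~\eqref{eq:apriori} and $\E_\nu R=\bar R+O(n^\varepsilon)$, this shows that $\E_\nu|R-\bar R|=O(n^{0.35})$. Since $\avR=\E_\nu[R\mid G]$ and $\xi(H_1)=\E_\nu[R\mid G,H_1]$, part (a) follows from Markov's inequality.

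On $\mathcal S$ we have $(1+\delta)^R\le\exp(O(n^{0.05+\varepsilon}))$, and~\eqref{eq:tail} applies. As in~\eqref{eq:apriori}, Lemma~\ref{lem:far} gives, for $K_1$ large enough,
\[
\E_\nu[(1+\delta)^R;\mathcal S^c,\text{ not close}]\le e^{O(n\theta)}\E_0[(p^*)^{-R};\mathcal S^c,\text{ not close}]\le e^{-n\theta}.
\]
So (b) also follows from Markov's inequality.

For (c), we work in $G(n,p)$. The Lipschitz property gives
\[
\E[e^{-f};H_1\cup H_2\subset G]\le(pe^\theta)^{e(H_2\setminus H_1)}\E[e^{-f};H_1\subset G].
\]
By Lemma~\ref{lem:close}, the sum over close pairs is $O(\E[Xe^{-f}])=O(1)$. Since whp $e^f\le2X$, this proves (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
Condition on a graph $G$ as in Lemma~\ref{lem:typical} with no $(\theta/2)$-heavy edge, with $|M-Np_1|\le n^{0.8}$, and with $\mu_me^{U(G)}\ge\exp(n^{0.2})$. Let $G'$ keep each edge of $G$ independently with probability $\rho=(m-n^{0.6})/M$. By the assumption on $m$, the number $\alpha=1/\rho-1$ lies in $(0,\delta]$. The variance of $e(G')$ is $O(n^{1.05})$, so we can couple the graphs so that whp $G'\subset G_m$. Since $(m/M)^{2n}\ge\mu_m/\mu_M$, we also have $X\rho^{2n}\ge\exp(n^{0.2}/2)$.

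Let $\mathcal H'$ be the family of copies in (a). For $H_1\in\mathcal H'$, define
\[
T(H_1)=\prod_{a\in H_1}\frac{\one_{a\in G'}}\rho\prod_{a\in G\setminus H_1}\Big(1-\xi_a\Big(\frac{\one_{a\in G'}}\rho-1\Big)\Big).
\]
This variable has mean $1$ and vanishes unless $H_1\subset G'$. By independence,
\begin{align*}
\E[T(H_1)T(H_2)]&=\rho^{-R}\prod_{a\in H_1\triangle H_2}(1-\alpha\xi_a)\prod_{a\in G\setminus(H_1\cup H_2)}(1+\alpha\xi_a^2)\\
&\le\rho^{-R}\exp\big(\alpha\avR-\alpha\xi(H_1\triangle H_2)\big).
\end{align*}
We have $\xi(H_1\triangle H_2)\ge2\bar R-2n^{0.4}-\theta R$. So if $R\le\bar R+n^{0.35}$, the bound is at most $\exp(O(\delta n^{0.4}))=1+o(1)$. By (b) and (c), the other pairs contribute in total at most
\[
\exp(O(n^{0.05}))\big(X^2\exp(-n^{0.1})+nX\rho^{-2n}\big)=o(X^2).
\]
By Chebyshev's inequality, whp $\sum_{H_1\in\mathcal H'}T(H_1)\ne0$, and then $G'$ contains a copy.
\end{proof}

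\section{Higher powers}\label{sec:higher}
In this section $k\ge3$, and we prove Proposition~\ref{prop:higher}. A move of a copy $H_1$ is \emph{available} in $G$ if its new edges lie in $G$. Let $w(H_1,G)$ be the reciprocal of the number of compatible sets of available moves, including the empty set. This is a decreasing function of $G$ that depends only on the chords of $H_1$. Put $\bar w(p)=\E w(H,G(n,p))$. The next lemma is proved in Section~\ref{app:g}.

\begin{lemma}\label{lem:weight}
There is a rational polynomial $g_k(p)=p^2/2+p^3/4+\dotsb$ of degree at most $k$ such that $\ln\bar w(p)=-ng_k(p)+o(1)$ for $p=O(p^*)$.
\end{lemma}

Fix $x_1\in\mathbb R$, and let $m=m(x_1)$, $p=m/N$ and $\bar w=\bar w(p)$. We have $1/p=O(np^2)$, $p/p^*-1=\Theta(p^2)$ and $\delta=\Theta(p^{3/2})$. By~\eqref{eq:phat} and~\eqref{eq:mu},
\[
\mu_m\bar w=e^{x_1}+o(1),\qquad|\mathcal H|p^{kn}=e^{O(np^2)}.
\]
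We condition on a value of $M$ for which $p'=M/N$ lies in $[(1+\delta/2)p^*,(1+2\delta)p^*]$; this holds whp. The variable
\[
Z=\sum_{H_1\subset G_m}w(H_1,G_m)
\]
will turn out to count the clusters of copies in $G_m$.

\subsection{Comparison with independent edges}
Under $\tilde\P$, let each pair independently lie in $G_m$, in $G_M\setminus G_m$, or in neither, with probabilities $p$, $p'-p$ and $1-p'$.

\begin{lemma}\label{lem:transfer}
Let $J_0\subset J\subset T$ be sets of $O(n)$ pairs, let $\mathcal E=\{J_0\subset G_m,\ J\subset G_M\}$, and let $\psi\in[0,1]$ be determined by the states of the pairs in $T$. Then $\E\psi=O(\tilde\E\psi)$ and
\[
\E[\psi;\mathcal E]=\exp\Big(-\frac{q|J|^2}{2N}+o(1)\Big)\tilde\E[\psi;\mathcal E]+O(e^{-cn\delta})\tilde\P(\mathcal E).
\]
\end{lemma}
\begin{proof}
Let $t=|T|$, and consider an outcome with $t_1,t_2,t_3$ pairs of $T$ in the three states. The ratio of its probabilities under $\P$ and $\tilde\P$ is
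\[
\frac{(m)_{t_1}}{m^{t_1}}\cdot\frac{(M-m)_{t_2}}{(M-m)^{t_2}}\cdot\frac{(N-M)_{t_3}}{(N-M)^{t_3}}\cdot\frac{N^t}{(N)_t}=O(1).
\]
By Chernoff's bound, under $\tilde\P(\cdot\mid\mathcal E)$ we have $t_2=O(n\delta)$ and $t_1-pt=(1-p)|J|+O(np^{5/4})$ with probability $1-O(e^{-cn\delta})$. For such outcomes, as $n^3/m^2$ and $\delta/p$ are $o(1)$, the logarithm of the ratio is
\[
-\frac{t_1^2}{2m}-\frac{(t-t_1)^2}{2(N-m)}+\frac{t^2}{2N}+o(1)=-\frac{(t_1-pt)^2}{2Np(1-p)}+o(1)=-\frac{q|J|^2}{2N}+o(1).\qedhere
\]
\end{proof}

Since $e^{-cn\delta}=o(\bar w^2e^{-4k^2q})$, the additive error can be absorbed in all applications below. In particular, $\E Z=e^{x_1}+o(1)$. Let $\mathrm{red}(H_1)$ be the number of copies $H_2\ne H_1$ in $G_m$ that are reduced with respect to $H_1$. As $w$ is decreasing,
\[
\tilde\E[w(H_1,G_m);H_1\cup H_2\subset G_m]\le p^{kn+e(H_2\setminus H_1)}\bar w.
\]
Lemmas~\ref{lem:close} and~\ref{lem:transfer} therefore give
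\begin{equation}\label{eq:red}
\E\sum_{H_1\subset G_m}w(H_1,G_m)\,\mathrm{red}(H_1)=o(1).
\end{equation}

\subsection{The number of clusters}
\begin{lemma}\label{lem:L2}
We have $\E\big(e^{-x_1}Z-X(G_M)/\mu_M\big)^2\le e^{-x_1}+o(1)$.
\end{lemma}
\begin{proof}
For a copy $H_i$, put
\[
A_i=\frac{\one_{H_i\subset G_m}w(H_i,G_m)}{p^{kn}\bar w},\qquad B_i=\frac{\one_{H_i\subset G_M}}{p'^{kn}}.
\]
By~\eqref{eq:mu} and $1/p'=1/p+o(1)$, the expectation in the lemma equals
\begin{equation}\label{eq:L2}
e^{2k^2q}\,\E_0\big[(1+o(1))\E A_1A_2-(2+o(1))\E A_1B_2+(1+o(1))\E B_1B_2\big].
\end{equation}

We first estimate the three products under $\tilde\P$. Let $\Sigma=\sum_Fp_1^{e(F\setminus H_2)}$, where the sum is over the moves of $H_1$ whose set $F$ of new edges meets $H_2$. We claim that
\begin{equation}\label{eq:three}
\tilde\E B_1B_2=p'^{-R},\qquad\tilde\E A_1A_2\le p^{-R}e^{O(p^2R^+)},\qquad\tilde\E A_1B_2\ge(1-\Sigma)p'^{-R}.
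\end{equation}
The first is clear. For the second, define $w_i\ge w(H_i,G_m)$ by disregarding the $O(R^+)$ moves of $H_i$ that have a new edge short in both copies. Then $w_1$, $w_2$ and the event $H_1\cup H_2\subset G_m$ are independent. We have $w_i=w(H_i,G_m)$ if no disregarded move is available, so Harris's inequality~\cite{Har} gives $\bar w\ge(1-p^2)^{O(R^+)}\tilde\E w_i$. For the third, use $w(H_1,G_m)\ge w(H_1,G_m\cup H_2)$. Disregarding the moves counted in $\Sigma$ gives a decreasing weight with mean at least $\bar w$. It equals $w(H_1,G_m\cup H_2)$ if none of these moves is available in $G_m\cup H_2$, which is a decreasing event of probability at least $1-\Sigma$. Harris's inequality applies again.

Let $r=n^\varepsilon/p$. Each of $\delta r$, $p^2r$, $r/(np)$ and $r^2/n$ is $o(1)$. We split~\eqref{eq:L2} into three parts.

\emph{Pairs with $R^+\le r$.} Here $p^{-R}$ and $p'^{-R}$ are both $(1+o(1))p_1^{-R}$. Lemma~\ref{lem:transfer} with $J=H_1\cup H_2$ supplies the factor $e^{-4k^2q+o(1)}$ for all three products. So these pairs contribute at most
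\begin{equation}\label{eq:distant}
e^{-2k^2q}\,\E_0\big[p_1^{-R}\big(o(1)+3\min\{\Sigma,1\}\big)\big].
\end{equation}
Expanding $p_1^{-R}$ over subgraphs as in Lemma~\ref{lem:far}, and using $(n)_v=(1+o(1))n^v$ for $v\le2r$, gives
\[
\E_0[p_1^{-R};R\le r]\le\exp\big(2k^2q+s^2(p_1)+o(1)\big).
\]
By Lemmas~\ref{lem:variance} and~\ref{lem:far} and~\eqref{eq:closemass}, it follows that $\E_0p_1^{-R}=O(e^{2k^2q})$. Hence~\eqref{eq:distant} is $o(1)+O(\E_\nu\Sigma)$, where $\nu=\nu_{p_1,0}$.

Under $\nu$, let $n_1$ count the moves of $H_1$ available in $G$ that have a new edge in $H_2$, and let $n_0$ count the other available moves. Conditioning on $H_1,H_2$ gives $\E_\nu n_1=\E_\nu\Sigma$ and $\E_\nu n_0=O(np^2)$. Conditioning on $G,H_1$ and using Lemma~\ref{lem:heavy} gives $\E_\nu n_1\le k\theta\,\E_\nu(n_0+n_1)+o(1)$. Thus $\E_\nu\Sigma=O(\theta np^2)+o(1)=o(1)$.

\emph{Pairs with $R^+>r$ that are not close.} We drop the negative term. By~\eqref{eq:three}, the first bound in Lemma~\ref{lem:transfer}, and Lemma~\ref{lem:far}, the contribution is at most $e^{O(1/p)-cr}=o(1)$.

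\emph{Close pairs.} We again drop the negative term. The term $B_1B_2$ contributes $o(1)$ by~\eqref{eq:closemass}. Abbreviate $w(H_i)=w(H_i,G_m)$. By~\eqref{eq:decomp}, at most $(1+\mathrm{red}(H_1))/w(H_1)$ copies in $G_m$ are close to $H_1$. So, summing over close pairs in $G_m$,
\[
\sum w(H_1)w(H_2)\le\sum\frac{w(H_1)^2+w(H_2)^2}2\le\sum_{H_1\subset G_m}w(H_1)(1+\mathrm{red}(H_1)).
\]
By~\eqref{eq:red}, the right-hand side has mean $e^{x_1}+o(1)$. Thus the term $A_1A_2$ contributes at most $e^{-x_1}+o(1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:higher}}
We finish by subsampling, as Chin~\cite{Chin} does for Hamilton cycles in hypergraphs, but we apply this to clusters.

By Lemma~\ref{lem:far}, the expected number of pairs of copies in $G_m$ that are not close and have $R\ge np$ is at most $e^{O(np^2)-cnp}$. So whp there are none. Closeness is then an equivalence relation on the copies in $G_m$, and we call its classes \emph{clusters}. Their number is $\sum_{H_1\subset G_m}w'(H_1)$, where $1/w'(H_1)$ is the number of copies in $G_m$ close to $H_1$.

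Also, whp no copy in $G_m$ has more than $n\sqrt p$ available moves. Indeed, this would require $cn\sqrt p$ of its chords to be present, and by Chernoff's bound the expected number of such copies is at most $e^{O(np^2)-c'n\sqrt p}$. Then every compatible set of available moves gives a close copy. So $w'(H_1)\le w(H_1,G_m)$, with equality if $\mathrm{red}(H_1)=0$. By~\eqref{eq:red}, whp the number of clusters is $Z+o(1)$. Moreover, whp each cluster has a representative $H_1$ with $\mathrm{red}(H_1)=0$, since a cluster without one contributes at least $1$ to the sum in~\eqref{eq:red}.

All copies in a cluster arise from its representative by available moves. Hence all but $o(n)$ edges of the representative lie in every copy of the cluster. Different representatives share $o(n)$ edges, and their number is bounded in probability.

Now let $x<x_1$. We obtain $G_{m(x)}$ from $G_m$ by deleting $(x_1-x+o(1))m/(kn)$ uniformly random edges. A given set of $o(n)$ edges is whp untouched. So whp a cluster retains a copy exactly when its representative survives. For fixed $j$, any $j$ given representatives all survive with probability $e^{j(x-x_1)}+o(1)$. By inclusion--exclusion,
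\[
\P(\tau>m(x))=\E(1-e^{x-x_1})^Z+o(1).
\]
As $x_1\to\infty$, the function $u\mapsto(1-e^{x-x_1})^{e^{x_1}u}$ converges uniformly on $[0,\infty)$ to the Lipschitz function $u\mapsto\exp(-e^xu)$. By Lemma~\ref{lem:L2}, $\E|e^{-x_1}Z-e^{U(G_M)}|\le e^{-x_1/2}+o(1)$. Averaging over $M$, and letting first $n$ and then $x_1$ tend to infinity, completes the proof.\qed

\appendix
\section{Appendix}
\subsection{Proof of Lemma~\ref{lem:variance}}
Pieces with more than $n/(2k)$ vertices contribute $o(1)$ by~\eqref{eq:zsum}. By~\eqref{eq:mindef}, all other pieces with $v\ge3$ have $d\ge3k-3$. For $k\ge4$, the bound~\eqref{eq:zsum} now gives $s^2(p_1)=o(1)$.

Let $k\in\{2,3\}$. Pieces with $d>3k-3$ contribute $O(n^{2/k-1})$. Let $a_vn^2$ be the number of pieces with $v$ vertices and $d=3k-3$. These attain equality in the first inequality of~\eqref{eq:mindef}. So for $v\ge k+1$, both $C$ and its image are induced on arcs, and $a_v$ is the number of automorphisms of the $k$-th power of the $v$-vertex path. This number is $2$ for $v\ge2k+1$ (cf.~\cite{MPPS}). Indeed, the two ends are the only vertices of degree $k$, the neighbours of an end have distinct degrees, and fixing these vertices fixes the others in turn. For $k=v=3$, we count the $3n$ triangles of $H$, each with $18n$ embeddings. Checking the remaining small cases directly gives
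\[
(a_3,a_4,\dots)=(6,4,2,2,\dots)\ \text{ for }k=2,\qquad(a_3,a_4,\dots)=(54,24,12,4,2,2,\dots)\ \text{ for }k=3.
\]
These pieces contribute
\[
p_1^{k-3}\sum_{3\le v\le n/(2k)}a_v(np_1^k)^{2-v}(1-p_1)^{kv-3k+3}=(1+O(\delta+p_1))(p^*)^{k-3}\sum_{v\ge3}a_ve^{2-v},
\]
and the last sum equals $b_k$.\qed

\subsection{Proof of Lemma~\ref{lem:weight}}\label{app:g}
For a set $Q$ of chords of $H$, let $\hat w(Q)=\sum_{Q'\subset Q}(-1)^{|Q\setminus Q'|}w(H,Q')$. Then $\bar w(p)=\sum_Q\hat w(Q)p^{|Q|}$ and $|\hat w(Q)|\le2^{|Q|}$. Call two chords \emph{linked} if they have endpoints within distance $3L$, and call a non-empty set of chords a \emph{polymer} if it is connected under this relation. Both $w$ and $\hat w$ are multiplicative over unlinked sets. So $\bar w(p)$ is the sum, over all families of pairwise unlinked polymers, of the product of the weights $\hat w(Q)p^{|Q|}$.

We use the theorem of Koteck\'y and Preiss~\cite{KP} in the following form. Suppose that for every polymer $Q$,
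\[
\sum_{Q'\text{ linked to }Q}|\hat w(Q')|\,(e|p|)^{|Q'|}\le|Q|,
\]
where the sum is over polymers. Then $\ln\bar w(p)$ equals its cluster expansion, and the terms involving a polymer linked to $Q$ have total absolute value at most $|Q|$. This expansion is a sum, over connected multisets of polymers, of the product of their weights times a rational coefficient determined by the links between them. The coefficient is $1$ for a single polymer.

Each chord is linked to $O(1)$ chords, so the hypothesis holds when $|p|$ is at most a small constant. It follows that the terms of degree greater than $k$ in $p$ total $O(np^{k+1})=o(1)$. By rotational symmetry, the remaining terms equal $-ng_k(p)$ for a rational polynomial $g_k$ that does not depend on $n$. Since $\hat w$ vanishes on single chords, the coefficients of $p^2$ and $p^3$ in $\ln\bar w(p)$ are the sums of $\hat w$ over pairs and over triples of chords.

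It remains to list the moves with at most three new edges. Let $x<y$ be the first and last displaced vertices. If $x$ moves by $i$ places, it loses $\min\{i,k\}$ neighbours to the left of $[x,y]$. The vertex taking its place gains an edge to $x-k$, and so it must also lose an edge. The same holds at $y$. If $i\ge2$, then $x$ and $y$ account for all three lost edges, $y$ moves by one place, and $y$ must take the place of $x$. This is impossible. So $x$ and $y$ each move by one place. Exchanging the roles of the two copies shows that $x$ is swapped with $x+1$, and $y$ with $y-1$.

If $y=x+1$, the move is a single swap, with new edges $\{x-k,x+1\}$ and $\{x,x+k+1\}$. This pair has $\hat w=-1/2$. Otherwise, the third lost edge must be $\{x+1,y-1\}$ and the third new edge must be $\{x,y\}$, so $y-x\in\{k+1,k+2\}$. The other vertices of $[x,y]$ are intact, which forces them to stay in place. Both cases give a move, with new edges $\{x-k,x+1\}$, $\{x,y\}$ and $\{y-1,y+k\}$.

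For $y-x=k+2$, this triple makes one move available, so $\hat w=-1/2$. For $y-x=k+1$, it also makes the two single swaps available, so $w=1/4$ and $\hat w=1/4-2+3-1=1/4$. All other pairs and triples have $\hat w=0$. Each of the three configurations has $n$ rotations, so $g_k(p)=p^2/2+p^3/4+\dotsb$.\qed

\end{document}
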